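\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Semi-convex special Lagrangian graphs]{Minimality of $C^1$ semi-convex solutions and stability of Lipschitz singularities for the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

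\begin{document}

\begin{abstract}
We prove that every $C^1$ semi-convex viscosity solution of the special Lagrangian equation has an area-minimizing gradient graph, in all dimensions and for all phases. This answers a question of Mooney and Shankar. We then prove a conjecture of Mooney and Savin: the solutions obtained by rotating a Wang-Yuan example past the vertical have Lipschitz singularities, and their Legendre transforms solve a degenerate Bellman equation with compact free boundary. These singularities are stable. For every dimension $n\geq 3$ and every subcritical phase, there is an open set of continuous boundary data for which the gradient of the solution jumps on a set of positive $(n-1)$-dimensional measure.
\end{abstract}

\maketitle

\section{Introduction}

A smooth solution of the special Lagrangian equation is the potential of an area-minimizing submanifold. The Dirichlet problem, on the other hand, is solved in the class of viscosity solutions, and a viscosity solution can fail to have this geometric meaning. We show that for semi-convex solutions the only cause of such a failure is a discontinuity of the gradient. We also show that these discontinuities cannot in general be removed by perturbing the boundary data.

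For a symmetric $n\times n$ matrix $M$ with eigenvalues $\lambda_i$, let $F(M)=\sum_{i}\arctan\lambda_i$. The \textit{special Lagrangian equation} on a domain $\Omega\subset\R^n$ is
\begin{equation}\label{slag}
F(D^2u)=\Theta,
\end{equation}
where the phase $\Theta\in(-n\frac\pi2,n\frac\pi2)$ is a constant. The phase is \textit{subcritical} if $|\Theta|<(n-2)\frac\pi2$. Harvey-Lawson \cite{HL} showed that the gradient graph of a classical solution is calibrated in $\C^n=\R^n\times\R^n$ by $\operatorname{Re}(e^{-i\Theta}dz_1\wedge\dots\wedge dz_n)$, and hence minimizes area. In \cite{HL2} they proved the comparison principle for viscosity solutions, and solved the Dirichlet problem on a ball for every phase and all continuous boundary data.

We first fix the meaning of the gradient graph of a nonsmooth solution.

\begin{definition}\label{def1}
A function $u$ is \textit{semi-convex} if, locally, $u+\frac K2|x|^2$ is convex for some $K$. Its \textit{gradient graph} is
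\[
L_u=\{(x,y)\:\vert\: x\in\Omega,\ y\in\partial u(x)\},
\]
where $\partial u$ is the subdifferential. This is a Lipschitz submanifold (see Section \ref{Sec_rot}). At $\cH^n$-almost every point its tangent plane is spanned by vectors $(\cos\theta_j\, e_j,\sin\theta_j\, e_j)$, with $e_1,\dots,e_n$ orthonormal and $\theta_j\in(-\frac\pi2,\frac\pi2]$. We say that $L_u$ is \textit{special Lagrangian} if $\sum_j\theta_j=\Theta$ at $\cH^n$-almost every point. In this case $L_u$ is calibrated, and so it is area-minimizing.
\end{definition}

Our main regularity theorem reads as follows.

\begin{theorem}\label{Thm_min}
Let $u\in C^1(\Omega)$ be a semi-convex viscosity solution of \eqref{slag}, with $n\geq2$ and $\Theta$ arbitrary. Then $L_u$ is special Lagrangian, and it is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$.

If in addition $u\in C^{1,\beta}_{\mathrm{loc}}(\Omega)$ for some $\beta>\frac13$, then $u$ itself is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$. Both exceptional sets are empty when $n\leq4$.
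\end{theorem}

\begin{remark}
The hypothesis $u\in C^1$ cannot be dropped, by the example of Mooney-Savin \cite{MS}. The exponent $\frac13$ is sharp by the example of Nadirashvili-Vl\u{a}du\c{t} \cite{NV}. The bound $n-5$ is sharp by the $C^{1,1}$ example of Bhattacharya-Orriols-Skorobogatova \cite{BOS}.
\end{remark}

In low dimensions we obtain an exact characterization.

\begin{theorem}\label{Thm_low}
Let $u$ be a semi-convex viscosity solution of \eqref{slag}. If $n\leq4$, then $L_u$ is special Lagrangian if and only if $u\in C^1$. If $n=3$ and $|\Theta|<\frac\pi2$, then either $u\in C^1$ and $L_u$ is real analytic, or $u$ fails to be differentiable on a set of positive $\cH^2$ measure.
\end{theorem}

We next recall the solutions introduced in \cite[Section 3]{MS}. Wang-Yuan \cite{WY} constructed an analytic solution $w_0$ of $F(D^2w_0)=\frac\pi2$ near $0\in\R^3$ with $w_0(0)=0$ and
\begin{equation}\label{wy}
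Dw_0(0)=0,\quad D^2w_0(0)=\diag(1,1,0),\quad \lambda_{\min}(D^2w_0(z))=-|z|^2+O(|z|^3).
\end{equation}
Its Legendre transform is a $C^1$ solution with an isolated singularity. Let $w_\eps$, with $w_\eps(0)=0$, be the potential of the gradient graph of $w_0$ multiplied by $e^{i\eps}$. For small $\eps>0$, the Legendre transform $w_\eps^*(Dw_\eps(z))=z\cdot Dw_\eps(z)-w_\eps(z)$ is multivalued near the origin, but it is single-valued and analytic near a fixed small sphere $\partial B_R$. Let $\hat u_\eps$ be the viscosity solution of
\begin{equation}\label{msdir}
F(D^2\hat u_\eps)=-3\eps\ \text{ in }B_R,\qquad \hat u_\eps=w_\eps^*\ \text{ on }\partial B_R.
\end{equation}
Mooney and Savin conjectured that for all small $\eps>0$ these solutions have Lipschitz singularities, and that their Legendre transforms solve degenerate Bellman equations with compact free boundaries. We confirm both predictions.

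\begin{theorem}\label{Thm_MS}
Let $R>0$ be sufficiently small and let $0<r<R'<R$. For all sufficiently small $\eps>0$ the following hold.
\begin{enumerate}
\item The function $\hat u_\eps$ is semi-concave in $B_{R'}$ and analytic in $B_{R'}\setminus B_r$. It fails to be differentiable on a subset of $B_r$ of positive $\cH^2$ measure.
\item The Legendre transform $w$ of $\hat u_\eps|_{B_{R'}}$ is single-valued and locally $C^{1,1}$, and
\begin{equation}\label{bellman}
\max\Big\{F(D^2w)-\frac\pi2-3\eps,\ \det D^2w\Big\}=0\quad\text{a.e.}
\end{equation}
The first entry is negative on a set of positive measure. Outside a compact subset of its domain, $w$ is analytic and $\det D^2w<0$.
\end{enumerate}
\end{theorem}

Here $w$ is defined by $w(z)=x\cdot z-\hat u_\eps(x)$ whenever $z$ is a supergradient of $\hat u_\eps$ at $x\in B_{R'}$. The same mechanism works throughout the subcritical range, and it survives arbitrary small perturbations of the data.

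\begin{theorem}\label{Thm_stable}
Let $n\geq3$ and $|\Theta|<(n-2)\frac\pi2$. There is a nonempty open set $\mathcal U\subset C^0(\partial B_1)$ such that, for every $g\in\mathcal U$, the viscosity solution of \eqref{slag} in $B_1$ with boundary values $g$ fails to be differentiable on a subset of $B_{1/2}$ of positive $\cH^{n-1}$ measure.
\end{theorem}

\begin{remark}
Thus $C^1$ regularity is not generic at any subcritical phase, and it fails for some polynomial boundary data. The range of phases is optimal, since viscosity solutions are analytic when $|\Theta|\geq(n-2)\frac\pi2$; see \cite{WY2}.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{Thm_min} holds without semi-convexity. No semi-convexity is assumed in Theorems \ref{Thm_MS} and \ref{Thm_stable}; there it is established in the proof. We do not prove that the solution of \eqref{bellman} is $C^2$, or that its free boundary is smooth.
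\end{remark}

Let us place these results among the earlier ones. The first singular solutions of \eqref{slag} are due to Nadirashvili-Vl\u{a}du\c{t} \cite{NV} and Wang-Yuan \cite{WY}. Up to sign they are semi-convex and $C^{1,\alpha}$, and their gradient graphs are analytic and minimal. It was then asked whether all viscosity solutions are $C^1$ with minimal gradient graph; see the conjecture in the introduction of \cite{NV}. Mooney-Savin \cite{MS} answered in the negative, by gluing an explicit function with degenerate Hessian to a solution of a Cauchy problem. They also showed that the solutions of \eqref{msdir} do not have area-minimizing gradient graphs. Whether these solutions are $C^1$ was left open.

On the side of regularity, Chen-Shankar-Yuan \cite{CSY} extended the Lewy-Yuan rotation \cite{Y02} to nonsmooth potentials and proved that convex viscosity solutions are analytic. Mooney-Shankar \cite{MSh} proved analyticity under a sharp negative lower bound on the Hessian, and extended the example of \cite{MS} to all subcritical phases. In both works the central step is that the rotation of a solution is still a subsolution, which is false for general semi-convex solutions. Mooney and Shankar asked whether it is true for $C^1$ solutions, and hence whether these are minimal \cite[Sections 1 and 3]{MSh}. The closest result known to us is that of Fan \cite{Fan}: in dimension three, a $W^{2,1}$ semi-convex viscosity solution has a smooth, area-minimizing gradient graph. A $W^{2,1}$ semi-convex function is differentiable $\cH^{n-1}$-almost everywhere, so Theorem \ref{Thm_low} contains this result. The $W^{2,1}$ hypothesis excludes the difficulty met in the $C^1$ case: the Hessian of a $C^1$ convex function may have a Cantor part, and then its gradient graph is vertical on a set of positive measure.

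Our starting point is the work of Bhattacharya-Ogden \cite{BO} on Hamiltonian stationary graphs. They treat a singular potential as a smooth submanifold seen from a bad direction. A downward rotation gives regularity of the submanifold and the threshold $\frac13$, while rotating a Cauchy-Kovalevskaya solution up to the vertical, as in \cite{NV,WY}, gives the singular examples. Their notion of weak solution is defined on the submanifold and is compatible with rotation. The viscosity notion is not, and our task is to determine where it fails.

\subsection{Main ideas: $C^1$ solutions}
After a rotation, $u$ is encoded by a convex $C^{1,1}$ function $v$, and $u$ is $C^1$ exactly when $v$ is strictly convex. The equation passes to $v$ where $D^2v>0$. Suppose it fails on a set of positive measure, and consider the part of this set where the rank of $D^2v$ is largest. By Fubini's theorem we find two nearby points in it, separated essentially in a null direction, at which the derivatives of $v$ in the nondegenerate directions agree exactly. We interpolate linearly between paraboloids lying below $v$ on the slices through these two points. Any amount of strict convexity along the joining segment then produces a set of positive measure where the equation fails with larger rank. So $v$ is affine on that segment.

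\subsection{Main ideas: singular solutions}
We take an analytic special Lagrangian submanifold with one vertical tangent direction and tilt it slightly past the vertical, so that it folds. There is a range of rotation angles for which the rotated equation has a convex level set. A maximum principle for second differences then shows that the viscosity solution with the boundary values of the folded submanifold is semi-convex. If it were $C^1$, its gradient graph would be special Lagrangian by Theorem \ref{Thm_min}, and would coincide with the folded submanifold. This is impossible for a graph.

\subsection*{Organization}
Section \ref{Sec_rot} records how the equation behaves under rotation. Section \ref{Sec_min} contains the proofs of Theorems \ref{Thm_min} and \ref{Thm_low}, and Section \ref{Sec_sing} contains those of Theorems \ref{Thm_MS} and \ref{Thm_stable}.

\section{Rotation of viscosity solutions}\label{Sec_rot}

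The facts in this section are close to those in \cite{CSY} and \cite[Sections 2 and 3]{MSh}. We give the short proofs, because we need them for functions not yet known to be semi-convex.

\subsection*{Notation}
Balls $B_r$ are open and centered at the origin. We write $|E|$ for the Lebesgue measure of a set and $|A|$ for the operator norm of a matrix.

\medskip

Fix an angle $\gamma\in(0,\frac\pi2)$ and put $\kappa=\cot\gamma$. For a ball $B$ and $u\in C(\overline B)$, we always write
\begin{equation}\label{defv}
U(x)=u(x)+\frac\kappa2|x|^2,\qquad v(\xi)=\max_{x\in\overline B}\,\big(x\cdot\xi-U(x)\big).
\end{equation}
The function $v$ is convex on $\R^n$, and each maximizer in \eqref{defv} is a subgradient of $v$ at $\xi$. So if $v$ is differentiable at $\xi$, the maximizer is $Dv(\xi)$, and
\begin{equation}\label{conj}
U(Dv(\xi))=\xi\cdot Dv(\xi)-v(\xi).
\end{equation}
In that case $U$ has a supporting plane of slope $\xi$ at $Dv(\xi)$. In particular,
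\begin{equation}\label{nondiff}
\text{$u$ is not differentiable at $x\in B$ if $x$ has two preimages under $Dv$.}
\end{equation}

For $a\in\R$, and for a symmetric matrix $A$ with eigenvalues $a_i$, set
\[
\vartheta(a)=\gamma+\arctan\big(\kappa-(1+\kappa^2)a\big),\qquad
\Phi(A)=\sum_{i=1}^n\vartheta(a_i)=n\gamma-F\big((1+\kappa^2)A-\kappa I\big).
\]
Then
\begin{equation}\label{theta}
\vartheta(0)=\frac\pi2,\qquad \vartheta'(a)=-\frac1{a^2+(1-\kappa a)^2},\qquad \vartheta(a)=\arctan\Big(\frac1a-\kappa\Big)\ \text{ for }a>0.
\end{equation}
Thus $-\Phi$ is analytic and uniformly elliptic on bounded sets, and
\begin{equation}\label{inverse}
\Phi(A)=F(A^{-1}-\kappa I)\qquad\text{for }A>0.
\end{equation}

\begin{lemma}\label{Lem_touch}
Let $P$ be a $C^2$ function near $\xi_0$, and let $x_0\in B$.
\begin{enumerate}
\item[(a)] If $u$ is a viscosity supersolution of \eqref{slag} and $U(x)+P(\xi)-x\cdot\xi$ has a local minimum at $(x_0,\xi_0)$, then $\Phi(D^2P(\xi_0))\leq\Theta$.
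\item[(b)] Let $D^2P(\xi_0)>0$ and $DP(\xi_0)=x_0$, and define $P^*$ near $x_0$ by $P^*(DP(\xi))=\xi\cdot DP(\xi)-P(\xi)$. If $u$ is a viscosity subsolution of \eqref{slag} and $U-P^*$ has a local maximum at $x_0$, then $\Phi(D^2P(\xi_0))\geq\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D^2P^*(x_0)=D^2P(\xi_0)^{-1}$, part (b) follows from \eqref{inverse}. In (a) we have $DP(\xi_0)=x_0$ and $D^2P(\xi_0)\geq0$. Let $P_\sigma=P+\sigma|\xi-\xi_0|^2$ with $\sigma>0$. Substituting $\xi=(DP_\sigma)^{-1}(x)$ shows that $U-P_\sigma^*$ has a local minimum at $x_0$. Hence $\Phi(D^2P_\sigma(\xi_0))\leq\Theta$, and we let $\sigma\to0$.
\end{proof}

\begin{lemma}\label{Lem_ae}
Let $\cO\subset\R^n$ be an open set such that for $\xi\in\cO$ all maximizers in \eqref{defv} lie in $B$.
\begin{enumerate}
\item[(a)] If $u$ is a viscosity supersolution, then $\Phi(D^2v)\leq\Theta$ a.e.\ in $\cO$.
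\item[(b)] If $u$ is a viscosity subsolution and $v\in C^1(\cO)$, then $\Phi(D^2v)\geq\Theta$ a.e.\ in $\cO\cap\{D^2v>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Alexandrov's theorem, $v$ has a second order Taylor polynomial $T$ at almost every $\xi_0\in\cO$. Let $x_0=Dv(\xi_0)$. For (a), take $P=T+\sigma|\xi-\xi_0|^2$. Near $\xi_0$ we have $P\geq v$, so $U(x)+P(\xi)-x\cdot\xi\geq0$, with equality at $(x_0,\xi_0)$. We apply Lemma \ref{Lem_touch}(a) and let $\sigma\to0$.

For (b), take $P=T-\sigma|\xi-\xi_0|^2$ with $D^2P>0$. We have $P\leq v$ on a small closed ball about $\xi_0$. For $x$ near $x_0$, the minimum of $v(\xi)-x\cdot\xi$ over this ball is attained at an interior point $\xi$. So $x=Dv(\xi)$, and by \eqref{conj}
\[
U(x)=x\cdot\xi-v(\xi)\leq x\cdot\xi-P(\xi)\leq P^*(x),
\]
with equality at $x_0$. We apply Lemma \ref{Lem_touch}(b) and let $\sigma\to0$.
\end{proof}

Now let $u$ be semi-convex in $\Omega$, let $B\Subset\Omega$, and choose $\kappa$ so that $U$ is uniformly convex on $\overline B$. Then $v\in C^{1,1}(\R^n)$, the set $\cO=(Dv)^{-1}(B)=\partial U(B)$ is open, and the part of $L_u$ over $B$ is
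\[
\{(Dv(\xi),\ \xi-\kappa Dv(\xi))\:\vert\:\xi\in\cO\}.
\]
The angles in Definition \ref{def1} are $\theta_j=\vartheta(a_j)$, where $a_j$ are the eigenvalues of $D^2v$. So $L_u$ is special Lagrangian over $B$ exactly when
\begin{equation}\label{roteq}
\Phi(D^2v)=\Theta\quad\text{a.e.\ in }\cO.
\end{equation}
In the rotated coordinates $\bar x+i\bar y=e^{-i\gamma}(x+iy)$, this part of $L_u$ is the gradient graph of the $C^{1,1}$ function
\[
\bar u(\bar x)=\frac\kappa2|\bar x|^2-v\Big(\frac{\bar x}{\sin\gamma}\Big),
\]
and $F(D^2\bar u)=\Phi(D^2v)-n\gamma$.

\section{Minimality of $C^1$ solutions}\label{Sec_min}

By Lemma \ref{Lem_ae}, the only way for \eqref{roteq} to fail is that $\Phi(D^2v)<\Theta$ on a set of positive measure where $D^2v$ is degenerate. The next proposition shows that this forces segments in the graph of $v$. It uses nothing about the operator beyond continuity and monotonicity.

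\begin{proposition}\label{Prop_key}
Let $v$ be convex on $\R^n$ and locally $C^{1,1}$ in an open set $\cO$. Let $G$ be a continuous function on symmetric matrices with $G(A)\leq G(N)$ whenever $A\leq N$. For $0\leq j\leq n$, let $E_j$ be the set of points of $\cO$ at which $Dv$ is differentiable,
\[
G(D^2v)>0\qquad\text{and}\qquad\rank D^2v=j.
\]
Suppose that $k<n$, that $|E_k|>0$, and that $|E_j|=0$ for all $j>k$. Then the set $J$ of points having at least two preimages in $\cO$ under $Dv$ satisfies $\cH^k(J)>0$. In particular, $J$ is nonempty.
\end{proposition}

\begin{proof}
\textit{Step 1: localization.} By the theorems of Lusin and Egorov, $E_k$ contains a compact set $E$ of positive measure on which $D^2v$ is continuous and $Dv$ is uniformly differentiable. Let $\xi_*\in E$ be a density point and $A=D^2v(\xi_*)$. Choose orthonormal coordinates
\[
\xi=(p,\tau,t)\in\R^k\times\R^{n-k-1}\times\R\qquad\text{with}\qquad A=\diag(A',0,0),\quad A'>0.
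\]
The variables $p$ or $\tau$ may be absent. Fix $\delta\in(0,1)$ such that $A'>\delta I$ and
\begin{equation}\label{delta}
G(N)>0\qquad\text{whenever }|N-A|\leq3\delta.
\end{equation}
Below, $C$ denotes constants depending only on $A$ and $n$, and $\eta>0$ is small depending on $A$, $n$ and $\delta$. Choose $\rho>0$ so small that the ball $\{|\zeta-\xi_*|\leq10\rho\}$ lies in $\cO$ and, after replacing $E$ by $E\cap\{|\xi-\xi_*|\leq\rho\}$,
\begin{equation}\label{taylor1}
|Dv(\zeta)-Dv(\xi)-A(\zeta-\xi)|\leq\eta|\zeta-\xi|\qquad\text{for }\xi\in E,\ |\zeta-\xi_*|\leq10\rho.
\end{equation}
We still have $|E|>0$. Integrating along segments, we obtain for the same $\xi$ and $\zeta$
\begin{equation}\label{taylor2}
\Big|v(\zeta)-v(\xi)-Dv(\xi)\cdot(\zeta-\xi)-\frac12\langle A(\zeta-\xi),\zeta-\xi\rangle\Big|\leq\frac\eta2|\zeta-\xi|^2.
\end{equation}
Consider the map
\[
\Psi(\xi)=(D_pv(\xi),\tau,t).
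\]
By \eqref{taylor1}, on $E$ it differs from the invertible linear map $(A'p,\tau,t)$ by an $\eta$-Lipschitz map. So $\Psi$ is bi-Lipschitz on $E$, and $|\Psi(E)|>0$.

\medskip
\textit{Step 2: a barrier between two slices.} We claim that if $\xi_0\neq\xi_1$ are points of $E$ whose images under $\Psi$ differ only in the last coordinate, then $v$ is affine on the segment $[\xi_0,\xi_1]$.

Since $\Psi$ is injective on $E$, we may assume that the difference $h=t_1-t_0$ of the last coordinates is positive. Replace $v$ by
\[
h^{-2}\big(v(\xi_0+h\xi)-v(\xi_0)-hDv(\xi_0)\cdot\xi\big).
\]
This does not change the values taken by the Hessian. Now
\[
\xi_0=0,\quad v(0)=0,\quad Dv(0)=0,\quad \xi_1=(p_1,0,1),\quad Dv(\xi_1)=(0,q,s)
\]
for some $p_1,q,s$. Since $h\leq2\rho$, the estimates \eqref{taylor1} and \eqref{taylor2} hold for $\xi\in\{0,\xi_1\}$ and for $\zeta=\xi_1$ or $|\zeta|\leq4$. Taking $\xi=0$ and $\zeta=\xi_1$ gives $|(A'p_1,q,s)|\leq\eta(1+|p_1|)$, and then
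\begin{equation}\label{small}
|p_1|+|q|+|v(\xi_1)|\leq C\eta.
\end{equation}
Put $z=(p-tp_1,\tau)\in\R^{n-1}$ and $\hat A=\diag(A',0)$. On the slanted cylinder
\[
Z=\{0\leq t\leq1,\ |z|\leq1\}\subset B_3
\]
define the quadratic polynomial
\[
P(\xi)=t\,v(\xi_1)+t\,q\cdot\tau+\frac12\langle\hat Az,z\rangle-\frac\delta2|z|^2.
\]
On the face $t=0$ we use \eqref{taylor2} at $0$, and on the face $t=1$ we use \eqref{taylor2} at $\xi_1$. In both cases
\[
v-P\geq\frac{\delta-\eta}2|z|^2\geq0.
\]
On the lateral boundary $|z|=1$, the estimate \eqref{taylor2} at $0$ and \eqref{small} give $v-P\geq\frac\delta2-C\eta>0$. Therefore $v\geq P$ on $\partial Z$.

On the axis $z=0$, the polynomial $P$ is the chord of $v$ between $0$ and $\xi_1$. Suppose that the claim is false. By convexity, $v<P$ at some point of the axis. For small $\sigma>0$, the polynomial
\[
P_\sigma=P-\sigma t(1-t)
\]
then satisfies $v-P_\sigma\geq0$ on $\partial Z$ and $\min_Z(v-P_\sigma)<0$. For every sufficiently small vector $e$, the minimum of $v-P_\sigma-e\cdot\xi$ over $Z$ is attained in the interior. The Lipschitz map $D(v-P_\sigma)$ sends the set of these minimum points onto a ball, so this set has positive measure. At almost every one of its points,
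\begin{equation}\label{contact}
D^2v\geq D^2P_\sigma.
\end{equation}

By \eqref{small}, $|D^2P_\sigma-A|\leq\delta+C\eta+2\sigma\leq3\delta$. So \eqref{delta} and \eqref{contact} give $G(D^2v)>0$. Moreover, on the $(k+1)$-dimensional subspace $\{\tau=0\}$ the quadratic form of $D^2P_\sigma$ is
\[
\langle(A'-\delta I)(p-tp_1),p-tp_1\rangle+2\sigma t^2,
\]
which is positive definite. So \eqref{contact} also gives $\rank D^2v\geq k+1$. This contradicts $|E_j|=0$ for $j>k$, and proves the claim.

\medskip
\textit{Step 3: conclusion.} For a pair as in Step 2, the tangent plane of $v$ at the midpoint supports $v$ along the whole segment. Hence $Dv(\xi_0)=Dv(\xi_1)$, and this point lies in $J$. By Fubini's theorem, the set of $(x',\tau)\in\R^k\times\R^{n-k-1}$ for which the line $\{(x',\tau)\}\times\R$ meets $\Psi(E)$ in a set of positive length has positive measure. Each such $x'$ is the projection to $\R^k$ of a point of $J$. The projection of $J$ therefore has positive $k$-dimensional measure, and $\cH^k(J)>0$.
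\end{proof}

We can now answer the question of \cite{MSh} on subsolutions.

\begin{proposition}\label{Prop_sub}
Let $u\in C^1(\Omega)$ be a semi-convex viscosity subsolution of \eqref{slag}, and let $B$, $\kappa$, $\cO$ and $\bar u$ be as at the end of Section \ref{Sec_rot}. Then $\Phi(D^2v)\geq\Theta$ a.e.\ in $\cO$. Equivalently, $F(D^2\bar u)\geq\Theta-n\gamma$ almost everywhere, and hence in the viscosity sense.
\end{proposition}

\begin{proof}
We use Proposition \ref{Prop_key} with $G=\Theta-\Phi$. By Lemma \ref{Lem_ae}(b), $|E_n|=0$. If the assertion fails, there is a largest $k<n$ with $|E_k|>0$. Then $J\neq\emptyset$, and \eqref{nondiff} contradicts $u\in C^1$. For $C^{1,1}$ functions, an almost everywhere inequality implies the viscosity inequality, by the argument that gave \eqref{contact}.
\end{proof}

We will use the following known regularity theorem: a $C^{1,1}$ solution of the special Lagrangian equation is smooth, and hence real analytic, outside a relatively closed set of Hausdorff dimension at most $n-5$, which is empty if $n\leq4$. See \cite{BOS}, and \cite{Y01,NV2} for $n=3,4$.

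\begin{proof}[Proof of Theorem \ref{Thm_min}]
The statement is local. Lemma \ref{Lem_ae}(a) and Proposition \ref{Prop_sub} give \eqref{roteq}, so $L_u$ is special Lagrangian. The theorem just quoted, applied to $\bar u$, shows that $v$ is analytic outside a relatively closed set $S\subset\cO$ of dimension at most $n-5$. This proves the first assertion.

For the second we compare orders of vanishing, in the spirit of \cite[Section 2]{BO}. Let $\xi_0\in\cO\setminus S$ and $x_0=Dv(\xi_0)$. After translating and subtracting an affine function from $U$, we may assume that $x_0=\xi_0=0$ and $U(0)=v(0)=0$. From $U(x)\leq C|x|^{1+\beta}$ and \eqref{defv} we get
\[
v(\xi)\geq c|\xi|^{1+\frac1\beta}\quad\text{near }0,\qquad\text{where }1+\frac1\beta<4.
\]
If $D^2v(0)e=0$ for a unit vector $e$, then the smooth nonnegative function $v(te)$ is $O(t^4)$, which is a contradiction. So $D^2v(\xi_0)>0$, and $u$ is analytic near $x_0$. The map $Dv:\cO\to B$ is a Lipschitz homeomorphism with inverse $DU$. Hence $Dv(S)$ is relatively closed and has dimension at most $n-5$.
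\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_low}]
Let $n\leq4$. If $u\in C^1$, we apply Theorem \ref{Thm_min}. Conversely, if \eqref{roteq} holds, then $v$ is analytic in $\cO$. Suppose that the compact convex set $\partial U(x)=(Dv)^{-1}(x)\subset\cO$ contains two points for some $x\in B$. Its intersection with the line through them is a compact segment in $\cO$ on which $Dv=x$. By analyticity $Dv=x$ on a longer segment, which is impossible. So $U$ is differentiable everywhere and, being convex, is $C^1$.

Let $n=3$ and $|\Theta|<\frac\pi2$, and suppose that \eqref{roteq} fails over some ball. By Lemma \ref{Lem_ae}, $\Phi(D^2v)<\Theta$ and $\rank D^2v\leq2$ on a set of positive measure. A matrix $A\geq0$ of rank at most one has $\Phi(A)>\frac\pi2$ by \eqref{theta}. So Proposition \ref{Prop_key} applies with $G=\Theta-\Phi$ and $k=2$, and \eqref{nondiff} completes the proof.
\end{proof}

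\section{Singular solutions}\label{Sec_sing}

To apply Proposition \ref{Prop_key} to the solution of a Dirichlet problem, we must first show that its transform $v$ is $C^{1,1}$.

\subsection{Propagation of semi-convexity}
We impose the condition
\begin{equation}\label{angle}
n\gamma-\Theta\geq(n-2)\frac\pi2.
\end{equation}
Yuan \cite{Y06} proved that $\{F\geq c\}$ is convex for $c\geq(n-2)\frac\pi2$. So under \eqref{angle} the closed set $\{\Phi\leq\Theta\}$ is convex. This is an inverse convexity condition of the kind introduced by Alvarez-Lasry-Lions \cite{ALL}. It corresponds to the bound $\arctan\lambda_{\min}\geq(\Theta-\pi)/n$ of Ogden-Yuan \cite{OY}.

\begin{lemma}\label{Lem_prop}
Assume \eqref{angle}, and let $u\in C(\overline B)$ be a viscosity solution of \eqref{slag} in $B$. Let $\cO$ be a bounded open set such that for $\xi\in\overline\cO$ all maximizers in \eqref{defv} lie in $B$. Suppose that $v$ is smooth with $D^2v>0$ near $\partial\cO$. Then $v\in C^{1,1}_{\mathrm{loc}}(\cO)$, and for every unit vector $e$,
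\[
v_{ee}\leq\max_{\partial\cO}v_{ee}\quad\text{a.e.\ in }\cO.
\]
\end{lemma}

\begin{proof}
For $\xi$ in a neighborhood of $\overline\cO$, the maximizers lie in a fixed ball compactly contained in $B$. By Lemma \ref{Lem_ae}(a), $\Phi(D^2v)\leq\Theta$ a.e.\ in that neighborhood. The singular part of the Hessian of $v$ is nonnegative, $\Phi$ is decreasing, and $\{\Phi\leq\Theta\}$ is convex. So the mollifications $v_\sigma$ also satisfy $\Phi(D^2v_\sigma)\leq\Theta$ near $\overline\cO$. For small $h,\sigma>0$, the function
\[
P(\xi)=\frac12\big(v_\sigma(\xi+he)+v_\sigma(\xi-he)\big)+\sigma|\xi|^2
\]
thus satisfies $D^2P>0$, $\Phi(D^2P)<\Theta$ and $DP\in B$ on $\overline\cO$. By Lemma \ref{Lem_touch}(b),
\[
\psi(\xi)=U(DP(\xi))+P(\xi)-\xi\cdot DP(\xi)
\]
has no local maximum in $\cO$. Also $\psi\geq P-v$ by \eqref{defv}. Let $\sigma\to0$, and write $P_h=\frac12(v(\cdot+he)+v(\cdot-he))$. We obtain
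\begin{equation}\label{second}
\sup_{\cO}(P_h-v)\leq\max_{\partial\cO}\Big(P_h-v+\big[U(DP_h)+v-\xi\cdot DP_h\big]\Big).
\end{equation}
For $\xi\in\partial\cO$ we have $DP_h(\xi)=Dv(\xi')$ for some $\xi'$ with $|\xi'-\xi|=O(h^2)$. By \eqref{conj}, the term in square brackets equals
\[
v(\xi)-v(\xi')-Dv(\xi')\cdot(\xi-\xi')=O(h^4).
\]
Dividing \eqref{second} by $h^2/2$ and letting $h\to0$ gives the stated bound in the sense of distributions. Since $v$ is convex, it is locally $C^{1,1}$.
\end{proof}

\subsection{Tilting past the vertical}

\begin{definition}
Let $\cD$ be a closed ball centered at the origin. A \textit{folding family} consists of smooth functions $V_\eps$ on $\cD$, for small $\eps\geq0$, such that $\Phi(D^2V_\eps)=\Theta_\eps$ is constant, $V_\eps\to V_0$ in $C^2(\cD)$ as $\eps\to0$, and
\begin{enumerate}
\item[(F1)] $n\gamma-\Theta_0>(n-2)\frac\pi2$;
\item[(F2)] $DV_0(0)=0$, the matrix $A_0=D^2V_0(0)$ has rank $n-1$, and $D^2V_0>0$ in $\cD\setminus\{0\}$;
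\item[(F3)] $D^2V_\eps(0)$ has a negative eigenvalue for $\eps>0$.
\end{enumerate}
\end{definition}

For a continuous function $V$ on $\cD$, put $V^*(x)=\max_{\xi\in\cD}(x\cdot\xi-V(\xi))$, and let
\[
g_\eps=V_\eps^*-\frac\kappa2|x|^2.
\]
By (F2), $V_0$ is strictly convex, so $DV_0$ maps the interior of $\cD$ homeomorphically onto a neighborhood of the origin. We take $B=B_R$ with closure in this neighborhood. We fix $0<r<R'<R''<R$ and set
\[
\cO=(DV_0)^{-1}(B_{R''}).
\]
The function $g_0$ is a smooth solution of phase $\Theta_0$ in $\overline B\setminus\{0\}$, and $D^2V_0^*>0$ there.

\begin{lemma}\label{Lem_near}
Given a folding family and $\delta>0$, the following holds if $\cD$ is first shrunk sufficiently. For any radii as above, there is $\eta>0$ such that every viscosity solution $u\in C(\overline B)$ of \eqref{slag} with
\begin{equation}\label{close}
|\Theta-\Theta_0|+\max_{\partial B}|u-g_0|<\eta
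\end{equation}
has these properties:
\begin{enumerate}
\item[(i)] $v$ is locally $C^{1,1}$ near $\overline\cO$, $Dv(\overline\cO)\subset B$, and $|D^2v-A_0|\leq\delta$ a.e.\ in $\cO$;
\item[(ii)] $U$ is convex in $B_{R'}$, and $\partial U(B_{R'})=\cO\cap(Dv)^{-1}(B_{R'})$ lies in a compact subset of $\cO$ independent of $u$;
\item[(iii)] $u$ is analytic with $D^2U>0$ at every point of $Dv(\overline\cO)\setminus B_r$.
\end{enumerate}
Moreover, $Dv\to DV_0$ uniformly on $\overline\cO$ as the left side of \eqref{close} tends to zero.
\end{lemma}

\begin{proof}
Shrink $\cD$ so that $|D^2V_0-A_0|\leq\delta_1$ on $\cD$, with $\delta_1<1$ to be chosen in terms of $\delta$, $A_0$ and $\kappa$. It suffices to consider a sequence of solutions along which the left side of \eqref{close} tends to zero, and to prove the assertions far enough along the sequence. We omit the index.

We first show that $u\to g_0$ uniformly in $\overline B$. Let $P_\pm=V_0\pm\sigma|\xi|^2$, where $\sigma>0$ is so small that for $x\in\overline B$ the maximizers defining $P_\pm^*(x)$ are interior to $\cD$. Eventually $\Phi(D^2P_+)<\Theta<\Phi(D^2P_-)$ on $\cD$. By Lemma \ref{Lem_touch}, $U-P_+^*$ has no local maximum in $B$, and $U-P_-^*$ has no local minimum in $B$. Since $|P_\pm^*-V_0^*|\leq C\sigma$ and $\sigma$ is arbitrarily small, the convergence follows.

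We now use Savin's small perturbation theorem \cite[Theorem 1.1]{Sa}. It states that a viscosity solution of \eqref{slag} which is sufficiently close in $L^\infty(B_1)$ to a quadratic solution $Q$ is $C^{2,\alpha}$ in $B_{1/2}$, with Hessian as close to $D^2Q$ as we wish. The closeness required is uniform for bounded $D^2Q$. We apply it, after rescaling, on small balls in $B\setminus\{0\}$. For $Q$ we take the Taylor polynomial of $g_0$, corrected by a small multiple of $|x|^2$ so that its phase is $\Theta$. It follows that on each compact subset of $B\setminus\{0\}$, the solution $u$ is eventually analytic and converges to $g_0$ in $C^2$.

On a compact neighborhood of $\overline\cO$ we have $v\to V_0$ uniformly, and the maximizers in \eqref{defv} converge uniformly to $DV_0(\xi)$. For $\xi$ near $\partial\cO$ they therefore lie in a small ball on which $U$ is smooth and uniformly convex. So $v$ is smooth near $\partial\cO$, and $D^2v\to D^2V_0$ there. By (F1), Lemma \ref{Lem_prop} applies and gives
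\[
0\leq D^2v\leq A_0+2\delta_1I\quad\text{a.e.\ in }\cO.
\]
Let $N=A_0+2\delta_1I-D^2v\geq0$. By Lemma \ref{Lem_ae}(a) and uniform ellipticity,
\[
\Theta\geq\Phi(D^2v)\geq\Phi(A_0+2\delta_1I)+c\tr N\geq\Theta_0-C\delta_1+c\tr N,
\]
where $c,C>0$ depend only on $A_0$ and $\kappa$. This proves (i) if $\delta_1$ is small. We have also proved (iii) and the convergence of $Dv$.

Finally, let $\cO'=(DV_0)^{-1}(B_{(R'+R'')/2})\Subset\cO$. For $x\in\overline{B_{R'}}$, the minimum of $V_0-x\cdot\xi$ over $\overline{\cO'}$ is less than its minimum over $\partial\cO'$ by a fixed amount. Eventually the same is true of $v-x\cdot\xi$. By convexity, the latter function attains its minimum over $\R^n$, and only in $\cO'$. At a minimum point $x=Dv(\xi)$, so \eqref{conj} shows that $U$ agrees on $B_{R'}$ with the convex conjugate of $v$. This gives (ii).
\end{proof}

From now on $\delta$ is smaller than the positive eigenvalues of $A_0$, so that (i) implies $\rank D^2v\geq n-1$ a.e.\ in $\cO$.

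\begin{proposition}\label{Prop_fold}
In the setting of Lemma \ref{Lem_near}, for every sufficiently small $\eps>0$ there is $\eta_\eps>0$ with the following property. Let $u\in C(\overline B)$ be a viscosity solution of phase $\Theta_\eps$ with $|u-g_\eps|<\eta_\eps$ on $\partial B$. Then $u$ satisfies \eqref{close}, the set $\{\Phi(D^2v)<\Theta_\eps\}\subset\cO$ has positive measure, and $u$ fails to be differentiable on a subset of $B_r$ of positive $\cH^{n-1}$ measure.
\end{proposition}

\begin{proof}
First let $u$ be the solution with $u=g_\eps$ on $\partial B$. For small $\eps$ it satisfies \eqref{close}. We claim that
\begin{equation}\label{gap}
m:=\max_{\overline\cO}|V_\eps-v|>\max_{\partial\cO}|V_\eps-v|.
\end{equation}
Since $v$ is convex and $0\in\cO$, condition (F3) gives $m>0$.

Let $\mathcal A=\{r<|x|<R\}$. For $x\in\overline{\mathcal A}$ and small $\eps$, the maximizers defining $V_\eps^*(x)$ lie in a small ball about $(DV_0)^{-1}(x)$, on which $V_\eps$ is uniformly convex. So $V_\eps^*$ is there a local Legendre transform of $V_\eps$, and $g_\eps$ is a smooth solution of phase $\Theta_\eps$ in $\mathcal A$. Put $d=u-g_\eps=U-V_\eps^*$. For $x\in\overline B$ and $\xi\in\cD$, the definitions of $v$ and $V_\eps^*$ give
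\begin{align}
d(x)&\leq V_\eps(\xi)-v(\xi)&&\text{if }\ U(x)+v(\xi)=x\cdot\xi,\label{pair1}\\
d(x)&\geq V_\eps(\xi)-v(\xi)&&\text{if }\ V_\eps^*(x)+V_\eps(\xi)=x\cdot\xi.\label{pair2}
\end{align}
Each $x\in\partial B_r$ has partners $\xi\in\cO$ of both kinds. Hence $|d|\leq m$ on $\partial B_r$, while $d=0$ on $\partial B_R$. Each $\xi\in\partial\cO$ also has partners of both kinds, namely $Dv(\xi)$ and $DV_\eps(\xi)$. These are close to $\partial B_{R''}$, so they lie in $\mathcal A$.

If \eqref{gap} fails, then \eqref{pair1} or \eqref{pair2} gives a point of $\mathcal A$ at which $|d|\geq m$. So one of $\pm d$ attains a positive maximum over $\overline{\mathcal A}$ at an interior point. The strong maximum principle holds for the difference of a viscosity solution and a smooth solution. Indeed, Hopf's proof applies, because adding to $g_\eps$ a small multiple of a strict barrier for the linearized operator gives a strict barrier for \eqref{slag}. Thus $d$ is a nonzero constant, which contradicts $d=0$ on $\partial B_R$. This proves \eqref{gap}.

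By the comparison principle \cite{HL2}, changing the boundary values by less than $\eta_\eps$ changes $u$, and hence $v$, by less than $\eta_\eps$. So for small $\eta_\eps$, both \eqref{close} and \eqref{gap} hold for every $u$ in the statement. If $\Phi(D^2v)=\Theta_\eps$ a.e.\ in $\cO$, then the $C^{1,1}$ function $V_\eps-v$ solves a linear uniformly elliptic equation $a^{ij}\partial_{ij}(V_\eps-v)=0$ almost everywhere. In that case \eqref{gap} contradicts Alexandrov's maximum principle \cite[Theorem 9.1]{GT}. By Lemma \ref{Lem_ae}, it follows that $\Phi(D^2v)<\Theta_\eps$ on a set of positive measure, and that $D^2v$ has rank exactly $n-1$ at almost every point of this set. Proposition \ref{Prop_key} gives $\cH^{n-1}(J)>0$. By \eqref{nondiff}, $u$ is not differentiable at any point of $J$, and $J\subset B_r$ by Lemma \ref{Lem_near}(iii).
\end{proof}

\subsection{Proofs of Theorems \ref{Thm_MS} and \ref{Thm_stable}}

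\begin{proof}[Proof of Theorem \ref{Thm_MS}]
Take $\kappa=\frac32$, so that $\gamma>\frac\pi6$. For a function $f$, consider the transformation to a function $\tilde f$ given by
\begin{equation}\label{invol}
\xi=\kappa Df(z)-z,\qquad \tilde f(\xi)=\frac\kappa2|Df(z)|^2-f(z).
\end{equation}
If $f$ is $C^{1,1}$ and $z\mapsto\xi$ is injective and locally bi-Lipschitz, then differentiation gives
\[
D\tilde f(\xi)=Df(z),\qquad D^2\tilde f=D^2f\,(\kappa D^2f-I)^{-1}\quad\text{a.e.}
\]
The transformation is an involution. It acts on eigenvalues by $\lambda\mapsto a=\lambda/(\kappa\lambda-1)$, which exchanges $1$ and $2$, and which fixes $0$ and reverses signs near $0$. By \eqref{theta} and analyticity,
\begin{equation}\label{shift}
\vartheta(a)=\arctan\lambda-\frac\pi2\quad\text{if }a>\frac1\kappa,\qquad
\vartheta(a)=\arctan\lambda+\frac\pi2\quad\text{if }a<\frac1\kappa.
\end{equation}
Let $V_\eps=\tilde w_\eps$, which is defined on a fixed small ball. Since $F(D^2w_\eps)=\frac\pi2+3\eps$, formula \eqref{shift} gives $\Phi(D^2V_\eps)=3\eps$. So $\Theta_0=0$ and (F1) holds. Condition (F2) follows from \eqref{wy}, with $A_0=\diag(2,2,0)$. Condition (F3) holds because the smallest eigenvalue of $D^2w_\eps(0)$ is $\tan\eps>0$. Thus $V_\eps$ is a folding family.

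We apply Lemma \ref{Lem_near} with $\delta=\frac16$; this determines how small $R$ must be. For $x=Dw_\eps(z)\in\partial B_R$,
\[
g_\eps(x)=x\cdot\xi-V_\eps(\xi)-\frac\kappa2|x|^2=w_\eps(z)-x\cdot z=-w_\eps^*(x).
\]
So $u=-\hat u_\eps$ is the solution of phase $3\eps$ with boundary values $g_\eps$. Part (1) now follows from Lemma \ref{Lem_near} and Proposition \ref{Prop_fold}.

For part (2), let $\cO_1=\partial U(B_{R'})$. The supergradients of $\hat u_\eps$ over $B_{R'}$ are the vectors
\[
z(\xi)=\kappa Dv(\xi)-\xi,\qquad \xi\in\cO_1,
\]
taken at $x=Dv(\xi)$. By Lemma \ref{Lem_near}(i), $Dz$ is within $\frac14$ of $\diag(\frac12,\frac12,-1)$ a.e.\ in $\cO$. Hence
\begin{equation}\label{bilip}
|z(\xi)-z(\xi')|\geq\frac14|\xi-\xi'|
\end{equation}
on every ball contained in $\cO$. The map $z_0=\kappa DV_0-\mathrm{id}$ satisfies \eqref{bilip} on all of $\cD$, provided $\cD$ was taken small, and $z\to z_0$ uniformly on $\cO$ as $\eps\to0$. If $z(\xi)=z(\xi')$ with $\xi,\xi'\in\cO_1$, then $|\xi-\xi'|\leq8\sup_{\cO}|z-z_0|$. By Lemma \ref{Lem_near}(ii), for small $\eps$ the two points lie in a ball contained in $\cO$, and so they coincide.

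Thus $z$ is injective and locally bi-Lipschitz on $\cO_1$. By \eqref{conj},
\[
w(z(\xi))=x\cdot z(\xi)+u(x)=\frac\kappa2|Dv(\xi)|^2-v(\xi).
\]
So $w=\tilde v$ is a locally $C^{1,1}$ function on the open set $z(\cO_1)$. Its Hessian has two positive eigenvalues. The third is nonpositive, and it is negative exactly where $D^2v>0$. By \eqref{shift}, $F(D^2w)=\Phi(D^2v)+\frac\pi2$. Equation \eqref{bellman} is now a restatement of Lemma \ref{Lem_ae}. By Lemma \ref{Lem_near}(iii), $w$ is analytic with $\det D^2w<0$ outside the compact set $z(\partial U(\overline{B_r}))$. By Proposition \ref{Prop_fold}, the first entry in \eqref{bellman} is negative on a subset of this compact set of positive measure.
\end{proof}

It remains to construct folding families in every dimension. As in \cite{WY,BO}, we solve a Cauchy problem whose data make an eigenvalue attain a strict extremum. The fourth order polynomial below is modeled on that of \cite{WY}.

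\begin{lemma}\label{Lem_CK}
Let $n\geq3$ and $-(n-2)\frac\pi2<\Theta<\frac\pi2$. For a suitable $\gamma$, there is a folding family with $\Theta_\eps=\Theta$ for all $\eps$.
\end{lemma}

\begin{proof}
Let $\theta=(\Theta-\frac\pi2)/(n-1)$. The assumption on $\Theta$ gives $-\frac\pi2<\frac{\Theta-\pi}n<\theta<0$. Choose $\gamma$ with
\[
\frac{\Theta-\pi}n<\gamma-\frac\pi2<\theta.
\]
The first inequality is (F1). The second gives $\kappa+\tan\theta>0$. Let $a=(\kappa+\tan\theta)^{-1}$, so that $\vartheta(a)=\theta$ and $\kappa a>1$. Then $A_0=\diag(a,\dots,a,0)$ satisfies $\Phi(A_0)=\Theta$.

Write $\xi=(p,t)\in\R^{n-1}\times\R$. For a constant $\mu$ and a homogeneous quartic polynomial $q_0(p)$ to be chosen, set
\[
b=\frac\mu2(p_1^2-p_2^2),\qquad q=\frac{t^4}{12}+\frac{t^2}2\Big(|p|^2+\frac{|Db|^2}a\Big)+q_0,\qquad P=\frac a2|p|^2+tb+q.
\]
The smallest eigenvalue of $D^2P$ is
\begin{equation}\label{eig}
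a_n=q_{tt}-\frac{|Db|^2}a+O(|\xi|^3)=|\xi|^2+O(|\xi|^3).
\end{equation}
The other eigenvalues $a_i$ agree with those of $aI+tD^2b$ up to $O(|\xi|^2)$. Using this and the trace of $D^2P$, we find
\[
\sum_{i<n}(a_i-a)^2=2\mu^2t^2+O(|\xi|^3),\qquad\sum_{i<n}(a_i-a)=\Delta_pq+\frac{|Db|^2}a+O(|\xi|^3).
\]
Since $\Delta_pq=(n-1+2\mu^2/a)t^2+\Delta q_0$ and $\vartheta'(0)=-1$, we obtain
\begin{align*}
\Phi(D^2P)-\Theta={}&\Big[-1+(n-1)\vartheta'(a)+\mu^2\Big(\vartheta''(a)+\frac{2\vartheta'(a)}a\Big)\Big]t^2\\
&+\Big[-|p|^2+\vartheta'(a)\Big(\Delta q_0+\frac{|Db|^2}a\Big)\Big]+O(|\xi|^3).
\end{align*}
By \eqref{theta}, $\vartheta'(a)<0$ and
\[
\vartheta''(a)+\frac{2\vartheta'(a)}a=\frac{2(\kappa a-1)}{a\,(a^2+(1-\kappa a)^2)^2}>0.
\]
So we can choose a real $\mu$ for which the first bracket vanishes. The Laplacian maps homogeneous quartics onto homogeneous quadratics, so we can then choose $q_0$ for which the second bracket vanishes.

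Near $A_0$, the equation $\Phi(D^2V)=\Theta$ can be solved analytically for $V_{tt}$. We apply the Cauchy-Kovalevskaya Theorem with the data
\[
V_\eps(p,0)=\frac{a+\eps}2|p|^2+q_0(p),\qquad\partial_tV_\eps(p,0)=b(p),
\]
treating $\eps$ as an additional independent variable. The solutions are defined on a fixed ball and are analytic in $(\xi,\eps)$. The polynomial $P$ has the same Cauchy data as $V_0$ and solves the equation up to $O(|\xi|^3)$. The recursion for the Taylor coefficients therefore gives $V_0=P+O(|\xi|^5)$, and \eqref{eig} yields (F2) on a small ball $\cD$. Finally, $D^2V_\eps(0)=\diag(a+\eps,\dots,a+\eps,c_\eps)$ for some $c_\eps$. Since $\vartheta$ is strictly decreasing, the equation forces $c_\eps<0$ for $\eps>0$. This is (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_stable}]
Replacing $u$ by $-u$ changes the sign of the phase, so we may assume that $\Theta\leq0$. We apply Proposition \ref{Prop_fold} to the family of Lemma \ref{Lem_CK}, with $r=R/2$ and a fixed small $\eps>0$. Every solution whose boundary values lie in the open ball of radius $\eta_\eps$ about $g_\eps$ in $C^0(\partial B_R)$ fails to be differentiable on a subset of $B_{R/2}$ of positive $\cH^{n-1}$ measure. The rescaling $u\mapsto R^{-2}u(R\,\cdot)$ preserves \eqref{slag} and gives the required set $\mathcal U$.
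\end{proof}

\end{document}
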